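\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate,1]{label=\normalfont(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\any}{\,\cdot\,}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
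\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title{Complete multi-toric geometries with prescribed graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The singular orbits of a toric \(G_2\)- or \(\Spin(7)\)-manifold are recorded
  by a trivalent graph in \(\bR^4\). We show that every finite embedded graph
  obeying the known local conditions comes from a complete manifold, and that the
  metric on the torus at infinity can be prescribed freely at the same time. When
  the edge directions span the Lie algebra of the torus, the holonomy is full and
  the same graph is also realised by a complete metric of Euclidean volume
  growth. This metric is asymptotically conical if no two ends of the graph point
  the same way. The results involve no small parameter; they are obtained by a
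  continuity method from a priori estimates.
\end{abstract}

\maketitle

\section{Introduction}

One of the attractions of toric geometry is that manifolds can be produced from
combinatorial data, as in Delzant's theorem \cite{Delzant}. This persists for
Ricci-flat K\"ahler metrics. In dimension four, any finite subset of \(\bR^3\) and
any length for the circle at infinity determine a Gibbons-Hawking metric
\cite{GH,Bielawski}, and letting the circle grow gives a metric of Euclidean volume
growth. In dimension six, toric diagrams give Calabi-Yau cones \cite{FOW} and
asymptotically conical resolutions \cite{Goto,CH}, whilst Li \cite{Li} has found
metrics on \(\bC^3\) whose two-torus has any given shape at infinity; see also Ma
\cite{Ma}. Madsen \& Swann \cite{MS-G2,MS-Spin7} identified the corresponding data
for holonomy \(G_2\) with \(T^3\)-symmetry and for holonomy \(\Spin(7)\) with
\(T^4\)-symmetry. The multi-moment map sends the singular orbits to a trivalent
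graph in \(\bR^4\), with straight rational edges and zero tension at each vertex.

The complete toric examples in the literature have two sources. Those of Bryant \&
Salamon \cite{BS} and of Foscolo, Haskins \& Nordstr\"om \cite{FHN1} have
cohomogeneity one, and solve ordinary differential equations. The others are
perturbations of collapsed limits: they are circle or torus bundles with short
fibres over asymptotically conical spaces \cite{FHN2,Foscolo,Cavalleri}, and
include Cavalleri's examples \cite{Cavalleri}, the first with holonomy
\(\Spin(7)\). Graphs of such \(G_2\)-manifolds are computed in \cite{DMS}. For
\(\Spin(7)\), Madsen \& Swann \cite{MS-large} have shown that the first source
gives no complete simply-connected toric example with full holonomy. What is
missing, compared with the K\"ahler case, is a general existence theorem that works
far from any explicit solution.

In this paper, we prove such a theorem for toric geometries. The first conclusion,
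Theorem~\ref{thm:bounded}, is that for \emph{every} finite embedded graph
\(\Gamma\) satisfying the local conditions and for \emph{every} inner product on
the Lie algebra of \(T^4\), there is a complete toric \(\Spin(7)\)-manifold whose
graph is exactly \(\Gamma\) and whose torus has this metric at infinity. These are
precisely the data that occur when the Killing fields are bounded and the graph is
finite. The holonomy is \(\Spin(7)\) as soon as the edge directions span. The
second conclusion, Theorem~\ref{thm:cone}, is that each such spanning graph also
belongs to a complete metric with holonomy \(\Spin(7)\) and Euclidean volume
growth, which is asymptotically conical when the ends of \(\Gamma\) have distinct
directions. Both statements hold for \(G_2\) as well, see Theorem~\ref{thm:G2}. The
passage from a bounded torus to a conical end extends to all graphs the large
circle limit found in cohomogeneity one in \cite{FHN1} and studied further in
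\cite{FHN3}.

Our approach is a continuity method in the size of the graph. Very large graphs are
treated by gluing Taub-NUT metrics and Li's metrics into a solution of the
linearised equations, in the spirit of \cite{Foscolo-K3}, and then applying a
version of Joyce's \(L^2\) argument \cite{Joyce}. The essential step is closedness,
where there is no Monge-Amp\`ere equation to help. We prove that the torus differs
from its limit by at most \(C/\rho\) at a large distance \(\rho\) from the graph,
with \(C\) independent of the positions of the edges. This prevents collapse. The
fluxes of the torus bundle then show that a limit can only be singular where parts
of the graph collide. The same estimates control the limit in which the torus
becomes infinitely large. We do not prove that the metrics are unique, nor do we
give a rate of convergence to the asymptotic cones.

We begin in \S\ref{sec:toric} by writing the equations in a form that makes sense
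across the graph. The a priori estimates are in \S\ref{sec:bounded} and
\S\ref{sec:limits}, and \S\ref{sec:ends} describes the geometry along the unbounded
edges. The two existence theorems are proved in \S\ref{sec:existence} and
\S\ref{sec:cones}. Finally, \S\ref{sec:G2} specialises them to holonomy \(G_2\) and
gives examples.

\section{Toric \texorpdfstring{\(\Spin(7)\)}{Spin(7)}-manifolds}
\label{sec:toric}

Let \(T=\lt/2\pi\Lambda\) be a four-torus and let \(U_1,\dots,U_4\) be a basis of
\(\lt\), not necessarily integral. A \emph{toric \(\Spin(7)\)-manifold} is a
connected eight-manifold \(M\) with a torsion-free \(\Spin(7)\)-structure \(\Phi\)
and an effective action of \(T\) that preserves \(\Phi\) and has a multi-moment
map. This is an invariant map \(\nu\colon M\to\bR^4=\lt\) with
\[
  d\nu^i=(-1)^i\,\Phi(U_j,U_k,U_\ell,\any),
\]
for \((ijk\ell)\) a cyclic permutation of \((1234)\). As a map to \(\lt\), it
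changes by a constant factor when the basis is changed. Multiplying the metric
\(g\) by \(s^2\) multiplies \(\nu\) by \(s^4\). We write \(\vol T\) for the
covolume of \(2\pi\Lambda\) in the chosen basis.

We recall the results of \cite{MS-Spin7}. A non-trivial stabiliser is either a
circle, acting as the maximal torus of \(\SU(2)\) on \(\bC^2\), or a two-torus,
acting as the maximal torus of \(\SU(3)\) on \(\bC^3\). The induced map
\(\bar\nu\colon M/T\to\bR^4\) is a local homeomorphism. Put \(B=(g(U_i,U_j))\). On
the principal orbits, let \(V=B^{-1}\) and let \(\theta\) be the connection given
by \(g\). Then
\begin{equation}\label{eq:metric}
  g=\sum B_{ij}\,(\theta^i\theta^j+\det V\,d\nu^id\nu^j),
\end{equation}
and \(\Phi\) is given by a universal expression \(\Phi(V,\theta)\), which defines a
\(\Spin(7)\)-structure for any \(V>0\) and any connection. It consists of a term of
type \(\theta^3d\nu\) with constant coefficients, a term of type \(\theta^2d\nu^2\)
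whose coefficients are \(2\times2\) minors of \(V\), and a term of type
\(\theta\,d\nu^3\).

Write \((V\wedge V)^{ikj\ell}=V^{ij}V^{k\ell}-V^{i\ell}V^{kj}\), and extend this to
a symmetric bilinear product. Its values have the symmetries of a curvature tensor.
For such a tensor \(R\) on \(\bR^4\), let \(F(R)^j\) be the two-form dual to the
bivector \((\partial_\ell R^{ikj\ell})_{ik}\), and put
\[
  (\cD R)^{ij}=\partial_k\partial_\ell R^{ikj\ell}.
\]
Then \(\cD R\) is symmetric and divergence-free, and is dual to \(dF(R)\). If \(u\)
is symmetric with \(\Div u=0\), then \(\cD(2I\wedge u)=\Delta u\), where
\(\Delta=\sum\partial_k^2\). With a suitable orientation, the formulae of
\cite[\S3.1]{MS-Spin7} say that \(d\Phi(V,\theta)\) vanishes at a point exactly
when \(\Div V=0\) and \(d\theta=F(V\wedge V)\) there. As \(d\Phi(V,\theta)\) is
affine in \(d\theta\), it follows that
\begin{equation}\label{eq:torsion}
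  d\Phi(V,\theta)=\sum_j\bigl(d\theta-F(V\wedge V)\bigr)^j\wedge
  \bigl(U_j\hook\Phi(V,\theta)\bigr)\qquad\text{when }\Div V=0 .
\end{equation}
In the torsion-free case \(\cD(V\wedge V)=0\), which is the elliptic system
\begin{equation}\label{eq:elliptic}
  V^{k\ell}\partial_k\partial_\ell V^{ij}
  =\partial_kV^{i\ell}\,\partial_\ell V^{jk}.
\end{equation}
By \eqref{eq:metric}, the volume of \(M\) pushes forward to
\(\vol T\,\det V\,dx\), and
\begin{equation}\label{eq:laplace}
  g(d\nu^i,d\nu^j)=(\adj B)^{ij},\qquad
  \Delta_g(\chi\circ\nu)=(\det V)^{-1}V^{k\ell}\partial_k\partial_\ell\chi .
\end{equation}
In particular, \(\nu\) is harmonic. As \(g\) is Ricci-flat, each Killing field
satisfies \(\Delta_g\abs U^2=2\abs{\nabla U}^2\).

\subsection{The image graph}

We call \(\Gamma\subset\bR^4\) an \emph{admissible graph} if it is a finite union
of segments, half-lines and lines, the \emph{edges}, such that
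\begin{enumerate}
\item each edge \(e\) is parallel to a primitive vector \(n_e\in\Lambda\), and
  edges meet only at common endpoints, the \emph{vertices};
\item each endpoint lies on exactly three edges, whose outward primitive vectors
  sum to zero, any two of them being part of a basis of \(\Lambda\).
\end{enumerate}
By \cite{MS-Spin7}, the image of the singular orbits has this form locally, and the
stabiliser over \(e\) is the circle generated by \(n_e\). Each end of an unbounded
edge has an outward direction. We say \(\Gamma\) has \emph{distinct ends} if no two
of these directions agree.

A linear function that vanishes on the end directions of a component of \(\Gamma\)
attains its maximum on that component, so is constant there by (ii). Thus the ends
of a component span the same subspace of \(\lt\) as all of its edges.

Let \(\rho\) be the distance to \(\Gamma\). Parameterise \(e\) as \(x_e+tn_e\) and
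define a matrix-valued measure \(\sigma_\Gamma=\sum_e n_e\otimes n_e\,dt\). It is
divergence-free by (ii).

\begin{lemma}\label{lem:dist}
  Suppose \(\bar\nu\) is a homeomorphism, with graph \(\Gamma\), possibly infinite.
  Then for each bounded \(E\subset\bR^4\)
  \begin{equation}\label{eq:L1}
    \int_E(\abs V+\abs{V\wedge V})\,dx\leqslant
    \frac C{\vol T}\int_{\nu^{-1}(E)}(\abs B^3+\abs B^2),
  \end{equation}
  and as distributions on \(\bR^4\) we have
  \begin{equation}\label{eq:main}
    \Div V=0,\qquad \cD(V\wedge V)=-2\pi\sigma_\Gamma .
  \end{equation}
\end{lemma}

\begin{proof}
  The entries of \(V/\det V\) and \(V\wedge V/\det V\) are minors of \(B\), which
  gives \eqref{eq:L1}. The first equation of \eqref{eq:main} says that \(\nu\) is
  weakly harmonic on \(M\).

  Near an interior point of an edge, take \(U_1=n_e\) and let \(z\in\bC^2\) be the
  normal coordinate in \(M\). Then \(\rho\) and \(\det B\) are comparable to
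  \(\abs z^2\), and \(B_{1j}=O(\abs z^2)\). So
  \begin{equation}\label{eq:edge}
    V^{11}=O(\rho^{-1}),\qquad V^{ij}=O(1)\ \text{otherwise},
  \end{equation}
  and \(V\wedge V=O(\rho^{-1})\). The distribution \(\cD(V\wedge V)\) is supported
  on the edge. Cutting off at \(\rho=\varepsilon\to0\) shows that it kills test
  functions that vanish on the edge. Being symmetric and divergence-free, it is
  \(-c\,n_e\otimes n_e\,dt\) for a constant \(c\), determined by the flux of
  \(d\theta\) through a linking sphere. This constant is unchanged by scaling and by
  change of basis, so may be computed in the tangent model \(\bR^4\times\bC^2\).
  There \(V=\diag(1/2\rho,1,1,1)\) and \(c=2\pi\).

  Thus \(\cD(V\wedge V)+2\pi\sigma_\Gamma\) is supported on the vertices. It has
  order at most one, since \(V\wedge V\) is locally integrable. Its Fourier
  transform near each vertex is a symmetric matrix \(P(k)\) of degree at most one
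  with \(P(k)k=0\), and so is zero.
\end{proof}

In particular, the flux of \(d\theta\) through a two-sphere is \(2\pi\) times the
signed sum of the \(n_e\) over the edges that cross a spanning disc. Also, as \(V\)
and \(V\wedge V\) are push-forwards of continuous data on \(M\), equation
\eqref{eq:main} passes to smooth limits in which \(\nu\) is uniformly proper.

The linearisation of \eqref{eq:main} at \(V=I\) has the solution
\[
  V_\Gamma(x)=\frac1{2\pi}\int\frac{d\sigma_\Gamma(y)}{\abs{x-y}^2}
  =\sum_eh_e(x)\,n_e\otimes n_e,
\]
with \(\Div V_\Gamma=0\), \(\Delta V_\Gamma=-2\pi\sigma_\Gamma\) and
\(\abs{\partial^kV_\Gamma}\leqslant C_k\rho^{-1-k}\). Since
\((n\otimes n)\wedge(n\otimes n)=0\), only pairs of different edges contribute to
\(V_\Gamma\wedge V_\Gamma\). When \(\Gamma\) is one line, \(I+V_\Gamma\) is
therefore an exact solution. We call it the \emph{Taub-NUT model}; it is covered by
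the product of \(\bR^4\) with the Taub-NUT metric. In general \(V\) determines
\(M\), when \(M\) is complete, because \(\bR^4\setminus\Gamma\) is simply connected.

\section{Actions with bounded generators}
\label{sec:bounded}

From now on \(M\) is complete. We write \(D_r(p)\) for metric balls in \(M\) and
\(E_r\) for Euclidean balls about the origin of \(\bR^4\). We will use the following
facts about complete Ricci-flat eight-manifolds.
\begin{enumerate}[label=(\alph*)]
\item If \(f\geqslant0\) on \(D_{2r}\) is superharmonic, its mean over \(D_r\) is
  at most \(C\inf_{D_r}f\). If it is subharmonic, \(\sup_{D_r}f\) is at most \(C\)
  times its mean over \(D_{2r}\). See \cite{Saloff}.
\item If a Lipschitz harmonic map from a ball to \(\bR^k\) has gradients that are
  almost orthonormal in the mean, then a smaller ball is Gromov-Hausdorff close to a
  ball in some \(\bR^k\times Z\), with the map close to the projection. Conversely,
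  such closeness gives such a map. See \cite{CC1} and \cite[\S1]{CN}.
\item There is an \(\eta>0\) such that if \(D_2(p)\) is \(\eta\)-close to \(E_2\),
  and the image of \(\pi_1(D_\eta(p))\) in \(\pi_1(D_2(p))\) surjects to \(\bZ^4\),
  then the curvature is uniformly bounded on \(D_1(p)\). This is a case of Naber \&
  Zhang \cite[Theorem~1.1]{NZ}.
\end{enumerate}

Where \(B\leqslant I\), the function \(w=\tr(I-B)\) is non-negative and
superharmonic, \(\nu\) is \(1\)-Lipschitz and \(\det V\geqslant1\). Note that
replacing \(g\) by \(R^{-2}g\) and \(U_i\) by \(RU_i\) leaves \(B\) unchanged, and
divides \(\nu\) and the coordinates of lattice vectors by \(R\).

\begin{lemma}\label{lem:split}
  Let \((M_j,p_j)\) be complete and toric, with \(\nu(p_j)=0\). Suppose that on
  \(D_{100}(p_j)\) we have \(B\leqslant I\) and the diameters of the orbits tend to
  zero, and that \(\delta_j=\inf_{D_1(p_j)}w\to0\). Then
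  \(\nu\colon D_2(p_j)\to E_2\) is a Gromov-Hausdorff approximation, with error
  tending to zero.

  Suppose in addition that each \(\bar\nu\) is a homeomorphism and that the graphs
  converge to a closed set \(\Gamma_\infty\). Then for large \(j\)
  \[
    \vol D_2(p_j)\leqslant C\vol T,\qquad \int_{E_1}w\,dx\leqslant C\delta_j,
  \]
  with \(C\) universal, and \(V-I=O(\delta_j)\) in each \(C^k\)-norm on each compact
  subset of \(E_1\setminus\Gamma_\infty\).
\end{lemma}

\begin{proof}
  By (a), the mean of \(w\) over \(D_{50}\) is \(O(\delta_j)\). By
  \eqref{eq:laplace} and (b), the balls \(D_{10}\) subconverge to a ball in
  \(\bR^4\times Z\) and \(\nu\) to the projection. Suppose two points of the limit
  of \(D_2\) lie in one fibre. A tangent cone at the midpoint of a geodesic joining
  them splits off \(\bR^5\). So on some ball of fixed radius in \(M_j\) there are
  five harmonic functions with almost orthonormal gradients. The orbits are small,
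  so averaging over \(T\) changes these functions, and hence their gradients, by a
  small amount. We obtain five invariant functions with independent differentials at
  some principal point, which is impossible. This proves the first claim.

  When \(\bar\nu\) is a homeomorphism, preimages of connected sets are connected, so
  \(\nu^{-1}(E_r)\subset D_{2r}\) for fixed \(r\leqslant1\) and large \(j\). The set
  \(\{w\leqslant1/2\}\) has at least half the volume of \(D_2\), and there
  \(\det V\leqslant16\). This bounds \(\vol D_2\), and then
  \(\int_{E_1}w\,dx\leqslant(\vol T)^{-1}\int_{D_2}w\leqslant C\delta_j\).

  Over a ball that misses \(\Gamma_\infty\), the manifold \(M_j\) is the product of
  the ball and \(T\). So (c) bounds the curvature on a smaller ball. The Killing
  fields then have bounded derivatives of all orders, and \(V\to I\) smoothly. We may
  now regard \eqref{eq:elliptic} as a linear elliptic system for \(V-I\) with
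  bounded coefficients. Interior estimates bound its \(C^k\)-norms by its local
  \(L^1\)-norm, which is \(O(\delta_j)\).
\end{proof}

Suppose \(B\) is bounded on \(M\). By (a), the means of \(\abs U^2\) over
\(D_r(p)\) tend to \(\sup\abs U^2\) as \(r\to\infty\). So
\(B_\infty(U,U)=\sup\abs U^2\) is an inner product on \(\lt\). In an orthonormal
basis we have \(B\leqslant I\) and \(\inf w=0\). Applying Lemma~\ref{lem:split} to
\(R^{-2}g\), with \(R\to\infty\), shows that \(\nu\) is proper. A proper local
homeomorphism to \(\bR^4\) is a homeomorphism, so we have the following.

\begin{proposition}\label{prop:homeo}
  If \(M\) is a complete toric \(\Spin(7)\)-manifold and \(B\) is bounded, then
  \(\bar\nu\colon M/T\to\bR^4\) is a homeomorphism. Its graph \(\Gamma\) is
  admissible if it has finitely many edges. \qed
\end{proposition}

In this situation we say that \(M\) \emph{has data} \((\Gamma,B_\infty)\). As the
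lattice \(\Lambda\) is arbitrary, there is no loss in taking \(B_\infty=I\).

\begin{proposition}\label{prop:apriori}
  Let \(M\) have data \((\Gamma,I)\). There are positive constants, depending only
  on \(\Lambda\), the number of edges and a bound for the \(\abs{n_e}\), such that
  for all \(p,q\in M\)
  \begin{enumerate}
  \item \(\inf_{D_R(p)}w\leqslant C/R\) for \(R\geqslant R_0\);
  \item \(\abs{\partial^k(V-I)}\leqslant C_k\rho^{-1-k}\) where
    \(\rho\geqslant\rho_0\);
  \item \(\abs{\nu(p)-\nu(q)}\geqslant\frac12d(p,q)-C\);
  \item \(\vol D_r(p)\geqslant vr^8\) for \(r\leqslant1\).
  \end{enumerate}
\end{proposition}

\begin{proof}
  We claim that there are \(\kappa\in(0,1)\), \(\varepsilon\) and \(C\) with the
  following property. Suppose \(\frac12I\leqslant A\leqslant2I\) is a constant matrix
  with \(B\leqslant A\) on \(D_{100R}(p)\), and put
  \(\delta=\inf_{D_R(p)}\tr(A-B)\). If \(\delta+1/R\leqslant\varepsilon\), then
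  there is an \(A'\) with
  \begin{equation}\label{eq:decay}
    \abs{A'-A}\leqslant C\delta,\quad B\leqslant A'\text{ on }D_{100\kappa R}(p),
    \quad \inf_{D_{\kappa R}(p)}\tr(A'-B)\leqslant\frac\delta2+\frac CR .
  \end{equation}

  The value of \(\kappa<10^{-3}\) will be fixed below. Consider a sequence of
  counterexamples with \(\varepsilon\to0\) and \(C\to\infty\). If \(\delta R\) stays
  bounded, then \(A'=A\) works by (a). So we may assume \(\delta R\to\infty\). Change
  basis to make \(A=I\) and rescale to make \(R=1\); the first step changes \(\delta\)
  by a bounded factor. The graphs subconverge to a finite union \(\Gamma_\infty\) of
  segments and points. By Lemma~\ref{lem:split}, the matrices \((V-I)/\delta\)
  subconverge smoothly on \(E_1\setminus\Gamma_\infty\) to some \(u\geqslant0\). This
  limit is harmonic and divergence-free, and has a universal \(L^1\)-bound.

  We show that \(u\) extends smoothly. The set \(\Gamma_\infty\) is polar, so each
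  \(u(\xi,\xi)\) extends as a superharmonic function. Thus \(\mu=-\Delta u\) is a
  measure on \(\Gamma_\infty\) and \(\nabla u\) is locally integrable. The latter
  gives \(\Div u=0\) on all of \(E_1\), so \(\Div\mu=0\). Away from finitely many
  points, \(\mu\) is then locally of the form \(c\,n\otimes n\,dt\), where \(c\,n\) is
  the flux of \(F(2I\wedge u)\), up to sign. But this form is the limit of
  \(d\theta/\delta\), whose fluxes are \(O(1/\delta R)\). Hence \(c=0\). A
  divergence-free measure with finite support is zero, so \(u\) is harmonic on
  \(E_1\). In particular, \(\abs u+\abs{\nabla u}\leqslant C_1\) on \(E_{1/2}\) with
  \(C_1\) universal.

  Put \(A''=I-\delta\,(u(0)-400\,C_1\kappa I)\). Given a neighbourhood \(O\) of
  \(\Gamma_\infty\), far enough along the sequence we have
  \[
    0\leqslant A''-B\leqslant800\,C_1\kappa\delta I\qquad\text{over }
    E_{300\kappa}\setminus O .
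  \]
  For a unit \(U\in\lt\), the function \(f=\delta^{-1}((B-A'')(U,U))_+\) is
  subharmonic, and is bounded because \(B\leqslant I\). On \(D_{200\kappa}\) it
  vanishes outside \(\nu^{-1}(O)\). Splitting according to whether \(w>1/2\), we see
  that \(D_{200\kappa}\cap\nu^{-1}(O)\) has volume at most
  \(C(\delta+\abs O)\vol T\). On the other hand, \(D_{200\kappa}\) contains
  \(\nu^{-1}(E_{100\kappa})\), of volume at least \(\abs{E_{100\kappa}}\vol T\). As
  \(\abs O\) is arbitrarily small, (a) gives \(f\to0\) on \(D_{100\kappa}\). So
  \(A'=A''+C_1\kappa\delta I\) satisfies \(B\leqslant A'\) on \(D_{100\kappa}\), and
  \(\inf_{D_\kappa}\tr(A'-B)\leqslant4000\,C_1\kappa\delta\). For a small universal
  \(\kappa\), this is \eqref{eq:decay}, and the claim follows.

  Now start from \(A_0=I\) and a very large radius \(R\), so that \(\delta_0\) is as
  small as we like. Iterating at the radii \(R_i=\kappa^iR\) gives
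  \[
    \delta_i\leqslant2^{-i}\delta_0+C'/R_i,\qquad
    \abs{A_i-I}\leqslant C'(\delta_0+1/R_i).
  \]
  So the hypotheses persist while \(R_i\) exceeds a fixed \(R_0\). Letting
  \(R\to\infty\) with \(R_i\) fixed proves (i). Given (i), Lemma~\ref{lem:split} at
  the scales \(\rho/2\) and \(d(p,q)\) yields (ii) and (iii). By (iii), a ball of
  fixed radius about \(p\) contains the preimage of a unit ball, so has volume at
  least \(\abs{E_1}\vol T\). The Bishop-Gromov inequality gives (iv).
\end{proof}

\section{Non-collapsed limits}
\label{sec:limits}

Let \((M_j,p_j)\) be complete toric manifolds for which \(\bar\nu\) is a
homeomorphism and \(\vol D_1(p_j)\geqslant v\). We no longer assume a bound on
\(B\). A subsequence converges to a metric space \((X,p)\), about which we recall
the following from \cite{Anderson,CC1,CC2,CN}. Tangent cones of \(X\) are metric
cones, and so are tangent cones at infinity if \(X\) has Euclidean volume growth.
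The points with tangent cone \(\bR^8\) form an open, dense, connected \emph{regular
set}, on which the convergence is smooth. Any other tangent cone splits off at most
\(\bR^4\). Finally, let \(r_x\) be the largest \(r\leqslant1\) such that the
curvature is at most \(r^{-2}\) on \(D_r(x)\). Then \(\int_{D_R}r_x^{-1}\) is bounded
in terms of \(v\) and \(R\).

\begin{lemma}\label{lem:killing}
  If \(M\) is complete and Ricci-flat with \(\vol D_1(p)\geqslant v\), then each
  Killing field satisfies
  \(\sup_{D_R(p)}\abs U\leqslant C(v,R,r)\sup_{D_r(q)}\abs U\), for
  \(q\in D_R(p)\) and \(r\leqslant1\leqslant R\).
\end{lemma}

\begin{proof}
  Normalise the supremum on the right to be one, and put
  \(N=\abs U+r_x\abs{\nabla U}\). As \(r_x\) is \(1\)-Lipschitz and
  \(\nabla^2U\) is the curvature applied to \(U\), we have
  \(\abs{\nabla\log N}\leqslant C/r_x\). By the Poincar\'e inequality, \(\log N\) is a
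  bounded distance from a constant in \(L^1(D_{2R}(p))\). Interior estimates give
  \(N\leqslant C\) on \(D_{r/2}(q)\), so this constant is bounded above. Thus
  \((\log\abs U)_+\) has bounded mean. As \(\nabla U\) is skew,
  \(2\abs{\nabla_UU}^2\leqslant\abs U^2\abs{\nabla U}^2\), and this makes
  \(\log\abs U\) subharmonic. Now apply \S\ref{sec:bounded}(a).
\end{proof}

Call a sequence of bases of \(\lt\) \emph{adapted} if
\(\sup_{D_1(p_j)}\abs{\sum a_iU_i}\) is uniformly comparable to \(\abs a\). Such
bases always exist. By Lemma~\ref{lem:killing}, the \(U_i\) are then bounded on
bounded sets. Passing to a subsequence, we obtain an isometric action of
\(\la=\bR^4\) on \(X\) and, taking \(\nu(p_j)=0\), a locally Lipschitz map
\(\nu\colon X\to\bR^4\). On the regular set there is a torsion-free \(\Phi\) with
multi-moment map \(\nu\). The four limit fields commute and are independent over
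\(\bR\), so they are pointwise independent on an open dense set \(X_0\). We note two
consequences.
\begin{enumerate}[label=(\Alph*)]
\item Near the image of a point of \(X_0\), the graphs \(\Gamma_j\) are eventually
  absent and the matrices \(V\), and so the forms \(d\theta\), converge smoothly.
\item No sequence in \(T\) of a fixed finite order greater than one converges to the
  identity of \(X\). For otherwise, averaging a chart would give fixed points near
  \(X_0\), where \(T\) acts freely.
\end{enumerate}

A tangent cone \(C\) at \(x\in X\) is again a limit of this type. To find adapted
bases, adapt a basis of the subalgebra fixing \(x\), and complete it with fixed
elements \(U\in\la\) multiplied by the scale. The flows of the latter converge to
isometries of bounded displacement, that is, to translations. These are non-trivial,
since \(d(x,\exp(tU)x)/t\) has a positive limit as \(t\to0\), by subadditivity. Thus
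\[
  C=\bR^k\times C',\qquad\la=\bR^k\oplus\la_0,
\]
where \(\bR^k\) acts by translations and \(\la_0\) acts on the cone \(C'\) fixing
its vertex \(o\). We call any such limit \emph{graded}. The component
of \(\nu\) defined by three basis vectors, \(i\) of which are translations, is then
homogeneous of degree \(4-i\).

We will often use the following observation. Suppose a limit is a product
\(\bR\times Y\) and that the coordinate \(t\) on \(\bR\) is \(\la\)-invariant. Then
\(\partial_t\) preserves \(d\nu\), so \(\partial_t\nu\) is a constant. On \(X_0\) the
kernel of \(d\nu\) is tangent to the orbits, whilst \(\partial_t\) is orthogonal to
them. Hence
\begin{equation}\label{eq:linear}
  \nu(t,y)=\nu(0,y)+ct\qquad\text{with }c\neq0 .
\end{equation}

\begin{lemma}\label{lem:fibre}
  On a graded cone, \(\nu\) vanishes only on \(\bR^k\times\{o\}\). For any point
  \(x\) of any limit, there is an \(r>0\) such that no point of \(\nu^{-1}(\nu(x))\)
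  has distance in \((0,r)\) from the orbit of \(x\).
\end{lemma}

\begin{proof}
  If \(\nu(z)=0\) for some \(z\in C'\setminus\{o\}\), then \(\nu\) vanishes on the
  ray through \(z\). A tangent cone at \(z\) splits off the line tangent to this ray.
  The coordinate on it is invariant, being a limit of distances from
  \(\bR^k\times\{o\}\). The multi-moment map of this tangent cone is a limit of affine
  images of \(\nu\), so is constant on the line. This contradicts \eqref{eq:linear}.

  If the second claim failed, we could move the offending points by the action so
  that their distance from \(x\) is comparable to their distance from its orbit.
  Rescaling by these distances gives a tangent cone that contradicts the first claim.
\end{proof}

\begin{proposition}\label{prop:regular}
  Let \(x_j\in M_j\) converge to \(x\in X\). Suppose that, for some \(r>0\), each
  \(\nu(D_r(x_j))\) lies in a convex set that meets at most one edge of
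  \(\Gamma_j\), or meets only the three edges at one vertex. Then \(x\) is regular.
\end{proposition}

\begin{proof}
  Suppose not. Taking tangent cones repeatedly at singular points, we reach a graded
  cone \(C=\bR^m\times C(Z)\), where \(m\leqslant4\) and \(Z\) is a closed smooth
  manifold other than the unit sphere. After one more blow-up at a generic point of
  \(\bR^m\times\{o\}\), we may assume that \(\la_0\) acts trivially on \(\bR^m\). This
  cone is a limit of rescalings of the \(M_j\). In the corresponding coordinates, the
  part of \(\Gamma_j\) in a fixed ball is eventually contained in a union \(Y_j\) of
  three rays from one point. The edges crossing a flat three-disc all do so in the
  same sense, so by zero tension the flux through its boundary is \(0\) or
  \(\pm2\pi n_e\) for a single edge \(e\).

  \emph{Suppose \(k\geqslant3\).} Any three translations give a linear component of
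  \(\nu\), and so a further Euclidean factor. Hence \(k=3\), \(m=4\) and
  \(C(Z)=\bC^2/G\), with \(G\leqslant\SU(2)\) non-trivial. The group \(G\) is cyclic,
  because it commutes with \(\la_0\). Let \(m_0\) be a primitive generator of the
  circle acting effectively on \(\bC^2/G\). The graph of \(C\) is a line, and the flux
  through a linking sphere is \(2\pi\abs Gm_0\). By (A), there are primitive vectors
  \(\lambda_j\in\Lambda\) converging to \(\abs Gm_0\). The elements
  \(\exp(2\pi\lambda_j/\abs G)\) then contradict (B).

  \emph{Suppose \(k\leqslant2\).} No component of \(\nu\) has degree one, so \(m=k\)
  by \eqref{eq:linear}. The closure \(T_0\) of \(\exp\la_0\) in the isometry group of
  \(Z\) preserves \(\nu\), so its Lie algebra is \(\la_0\). Let \(\Lambda_0\) be its
  lattice. Dividing \(\bR^k\) by a lattice makes the regular set a toric manifold, so
  \(\nu\) induces a local homeomorphism
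  \((C(Z)\setminus\{o\})/T_0\to\bR^4\setminus\{0\}\). This is proper, by homogeneity
  and Lemma~\ref{lem:fibre}, and so is a homeomorphism. Its graph is invariant under
  dilations, so consists of finitely many rays, with primitive vectors \(m_i\). The
  total flux vanishes, giving \(\sum m_i=0\). Moreover,
  \(\pi_1(Z)=\Lambda_0/\langle m_i\rangle\) is finite by Myers' theorem, so the
  \(m_i\) span \(\la_0\). In particular, there are at least three rays, and they are
  not all parallel.

  The flux around each ray is non-zero, so by (A) each ray lies in the limit of the
  \(Y_j\). If the vertex of \(Y_j\) went to infinity, this limit would lie in parallel
  lines. So the limit lies in three rays from one point, which must be the origin.
  Thus there are exactly three \(m_i\), we have \(k=2\), and the primitive vectors
  \(n_1,n_2,n_3\) of \(Y_j\) converge to \(m_1,m_2,m_3\).

  If \(\langle m_i\rangle\ne\Lambda_0\), then \((am_1+bm_2)/\ell\in\Lambda_0\) for
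  some prime \(\ell\) not dividing both \(a\) and \(b\). As \(n_1,n_2\) are part of a
  basis of \(\Lambda\), the elements \(\exp(2\pi(an_1+bn_2)/\ell)\) have order
  \(\ell\). This contradicts (B), so \(Z\) is simply connected.

  Now \(C(Z)\) is a Calabi-Yau cone of complex dimension three, and \(T_0\) preserves
  its complex volume form. The Reeb field does not, so together they make \(C(Z)\)
  toric. Its moment cone has three edges and \(Z\) is simply connected, so \(C(Z)\) is
  \(\bC^3\) as a toric variety \cite{Lerman}. We finish as in \cite{GMSY}. The three
  coordinates are homogeneous harmonic functions whose degrees sum to three. By
  Lichnerowicz's estimate each degree is at least one, so all are equal to one. By
  Obata's theorem \(Z\) is the unit sphere, a contradiction.
\end{proof}

Say that admissible graphs \(\Gamma_j\) \emph{converge} to an admissible graph
\(\Gamma\) if they have a bounded number of edges, with directions in a fixed finite
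set, and if on each bounded region their edges and vertices eventually correspond to
those of \(\Gamma\) and converge to them.

\begin{proposition}\label{prop:compact}
  If \(M_j\) has data \((\Gamma_j,I)\) and \(\Gamma_j\to\Gamma\), then a subsequence,
  based at points over the origin, converges smoothly and equivariantly to a manifold
  with data \((\Gamma,I)\). Any manifold with data \((\Gamma,I)\) has bounded
  geometry.
\end{proposition}

\begin{proof}
  By Proposition~\ref{prop:apriori}, the sequence is non-collapsed and the fixed basis
  is adapted. As \(\nu\) is \(1\)-Lipschitz, Proposition~\ref{prop:regular} applies at
  every point, so the limit is smooth. The action on it is effective by (B). We have
  \(B\leqslant I\) and \(\inf w=0\) by Proposition~\ref{prop:apriori}(i). The graph is
  \(\Gamma\), by Proposition~\ref{prop:apriori}(iii) and \eqref{eq:main}. For the last
  claim, apply this to one manifold with varying base points. The translates of
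  \(\Gamma\) subconverge to a translate, to a union of disjoint parallel lines, or to
  the empty graph.
\end{proof}

The last argument also shows that \eqref{eq:edge} holds uniformly along the ends of
\(\Gamma\), and that Proposition~\ref{prop:apriori}(ii) holds on \(\{\rho>\delta\}\)
for any \(\delta>0\), with constants depending on \(M\) and \(\delta\).

\section{Behaviour along the ends}
\label{sec:ends}

Let \(S=-\Delta^{-1}\cD\). This is a matrix of second-order Riesz transforms, and
\(Sq\) is symmetric and divergence-free. We need two of its mapping properties. First,
suppose \(q\) has bounded integral over unit balls and that
\(\abs{\partial^kq}\leqslant C_k\rho^{-2-k}\) for \(\rho>\delta/2\) and all \(k\). Then
\begin{equation}\label{eq:pointwise}
  \abs{\partial^kSq}\leqslant C'_k\rho^{-2-k}\qquad\text{for }\rho>\delta .
\end{equation}
Indeed, the kernel is \(O(\abs{x-y}^{-4})\), the integral of \(\abs q\) over a ball of
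radius \(t\geqslant\delta/2\) is \(O(t^2)\), and the region
\(\abs{x-y}<\rho(x)/2\) is covered by the derivative bounds. Second, \(S\) is bounded
on
\[
  \cH=L^2\bigl(\bR^4,(1+\rho)^{-2}dx\bigr).
\]
This is because the weight is comparable to a sum of \(A_1\)-weights, one for each
edge; see \cite[Chapter~V]{Stein}. In both cases the constants do not depend on the
positions of the edges.

Let \(M\) have data \((\Gamma,I)\), and put
\[
  q=(V-I)\wedge(V-I),\qquad u=V-I-V_\Gamma .
\]
By \eqref{eq:main}, \(-\Delta u=\cD q\). So \(u-Sq\) is harmonic. Its means over unit
balls are bounded and tend to zero as \(\rho\to\infty\), so \(u=Sq\). In particular,
\(u\) satisfies \eqref{eq:pointwise}.

\begin{lemma}\label{lem:ends}
  \begin{enumerate}
  \item If \(U\in\lt\) is orthogonal to every \(n_e\), then \(U\) is parallel on
    \(M\).
  \item If \(\Gamma\) has distinct ends, then \(q\in\cH\) outside a compact set, and
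    \(\partial^ku\in\cH\) on \(\{\rho>\delta\}\), for all \(k\) and \(\delta>0\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  For a unit vector \(U\in\lt\), put \(y=(V-I)U\). Let \(\chi\) be a test function that
  is constant near the vertices, and whose support meets only edges orthogonal to
  \(U\). Evaluate \eqref{eq:main} on \(\chi\,U\otimes U\), and add the identity
  \(\Delta_g\abs U^2=2\abs{\nabla U}^2\) tested against \(\chi\circ\nu\). We have
  \(V(U,U)+B(U,U)=2+B(y,y)\), and terms linear in \(V\) integrate to zero since
  \(\Div V=0\). This leaves
  \begin{equation}\label{eq:energy}
    2\int\chi\abs{\nabla U}^2\det V\,dx
    =\int\bigl(B(y,y)V^{k\ell}-y^ky^\ell\bigr)\partial_k\partial_\ell\chi\,dx .
  \end{equation}

  In case (i), \(y=uU\). So \(\abs y\leqslant C(1+\rho)^{-2}\) away from the vertices,
  by \eqref{eq:pointwise} and \eqref{eq:edge}. Also
  \(\abs V\leqslant C(1+\rho^{-1})\) there. For a cut-off at radius \(R\), the right
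  side of \eqref{eq:energy} is \(O(1/R)\). Hence \(\nabla U=0\).

  For (ii), fix an end, with direction \(n\) and distance parameter \(s\), and work in a
  narrow cone \(\rho\leqslant cs\) about it. Take \(U\perp n\). The other edges are at
  distance comparable to \(s\), so
  \[
    \abs y\leqslant C\bigl(s^{-1}+(1+\rho)^{-2}\bigr).
  \]
  Let \(\chi\) be the product of a cut-off to \(s\sim s_0\) and a cut-off to
  \(\rho\lesssim\sqrt{s_0}\). The region \(\rho\sim\sqrt{s_0}\) has volume
  \(O(s_0^{5/2})\), and there \(\abs y=O(s_0^{-1})\) and
  \(\abs{\partial^2\chi}=O(s_0^{-1})\). Elsewhere
  \(\abs{\partial^2\chi}=O(s_0^{-2})\), and the contribution to \eqref{eq:energy} is
  \(O(s_0^{-1})\). So the right side is \(O(s_0^{-1/2})\). Summing over dyadic \(s_0\)
  shows that \(\nabla U\) is square-integrable over \(\{\rho\leqslant\sqrt s\}\).

  We deduce that
  \begin{equation}\label{eq:y}
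    \int\abs y^2\rho^{-2}(1+\rho)^{-2}\,dx<\infty
  \end{equation}
  on the cone. For \(\rho\geqslant\sqrt s\) this follows from \(\abs y\leqslant C/s\).
  Otherwise, consider \(b=(B-I)U\), so that \(y=-Vb\). Commuting Killing fields satisfy
  \(d\,g(U,U')=-2(\nabla_{U'}U)^\flat\), whence
  \(\abs{\nabla b}\leqslant C\abs{\nabla U}\). For \(1\leqslant\rho\leqslant\sqrt s\),
  integrating radially inwards from \(\rho=\sqrt s\) gives
  \[
    \abs y^2\leqslant C\abs b^2\leqslant
    Cs^{-2}+C\int_1^{\sqrt s}\abs{\nabla U}^2\rho^2\,d\rho,
  \]
  which is enough. Finally, consider the part of \(\{\rho\leqslant1\}\) over a unit
  interval in \(s\). The component \(b\cdot n=g(U,n)\) vanishes to second order on the
  singular orbits. So by \eqref{eq:edge}, \(\sup\abs y\) is bounded by the
  \(C^2\)-norm of \(b\) on \(M\). The two-form \(\nabla U\) is closed and coclosed.
  Hence this norm is bounded by the \(L^2\)-norms of \(b\) on
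  \(\{1\leqslant\rho\leqslant2\}\) and of \(\nabla U\) on \(\{\rho\leqslant2\}\), over a
  longer interval. These are square-summable, proving \eqref{eq:y}.

  In a basis containing \(n\), each \(2\times2\) minor of \(V-I\) involves a row of the
  form \(y\), and \(\abs{V-I}\leqslant C/\rho\). So \eqref{eq:y} gives \(q\in\cH\) on the
  cones. Between the cones, \(q=O(\abs x^{-2})\). The part of \(q\) in a compact set is
  integrable and is smooth off \(\Gamma\), and its image under \(S\) decays like
  \(\abs x^{-4}\). Thus \(u=Sq\) lies in \(\cH\) on \(\{\rho>\delta\}\). Off \(\Gamma\),
  we have
  \[
    \cD\bigl((V+I+V_\Gamma)\wedge u\bigr)=-\cD(V_\Gamma\wedge V_\Gamma).
  \]
  All factors are divergence-free, so this is a linear elliptic system for \(u\), with
  principal part \(\frac12(V+I+V_\Gamma)^{k\ell}\partial_k\partial_\ell\). The tensor
  \(V_\Gamma\wedge V_\Gamma\) and its derivatives are \(O(\rho^{-1}(1+\abs x)^{-1})\) on
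  \(\{\rho>\delta\}\), so lie in \(\cH\). Interior estimates complete the proof.
\end{proof}

In case (ii), \(u\) tends to zero along each end. By Proposition~\ref{prop:compact},
\(M\) therefore converges smoothly and equivariantly along each end to the Taub-NUT
model of the corresponding line.

\section{Complete \texorpdfstring{\(\Spin(7)\)}{Spin(7)}-manifolds with prescribed
graph}
\label{sec:existence}

\subsection{Correcting approximate solutions}

The iteration in the next lemma is that of Joyce \cite[Chapter~13]{Joyce}, carried out
on a complete manifold and with a constraint on the periods.

\begin{lemma}\label{lem:joyce}
  Let \(\Phi_0\) be a complete \(\Spin(7)\)-structure of bounded geometry, invariant
  under a torus without fixed points. Let \(Z_1,\dots,Z_m\) be closed, oriented,
  invariant submanifolds of dimension four. Suppose \(\Psi\) is a closed invariant
  four-form with \(\norm{\Psi-\Phi_0}_{H^{10}}\leqslant\varepsilon\), where
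  \(\varepsilon\) is small in terms of the geometry bounds. Then there is an invariant
  torsion-free \(\Spin(7)\)-structure \(\Phi\) with
  \(\norm{\Phi-\Phi_0}_{H^{10}}\leqslant C\varepsilon\) and
  \(\int_{Z_i}\Phi=\int_{Z_i}\Psi\) for all \(i\).
\end{lemma}

\begin{proof}
  Anti-self-dual four-forms are tangent to the space of \(\Spin(7)\)-structures. So for
  small anti-self-dual \(\eta\) there is a structure \(\Phi_0+\eta+Q(\eta)\), with \(Q\)
  a smooth pointwise map vanishing to second order.

  For a four-form \(\xi\in L^2\), let \(P\xi\) be its projection to the closure of the
  coexact forms. Then \(K_0\xi=P\xi-{*P\xi}\) is anti-self-dual and
  \(\zeta=K_0\xi-\xi\) is closed. As \(dP\xi=d\xi\) and \(d^*P\xi=0\), the operator
  \(K_0\) is bounded on \(H^{10}\).

  Let \(\sigma_i\) be an invariant Thom form for \(Z_i\), and let \(h_i\) be its
  \(L^2\)-harmonic part. Then \(\int_{Z_i}\zeta=\int\zeta\wedge h_i\) for closed
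  \(\zeta\in H^{10}\). Thom forms have equivariant extensions and there are no fixed
  points, so localisation \cite[\S7.2]{BGV} gives
  \(\int h_i\wedge h_j=\int\sigma_i\wedge\sigma_j=0\). Hence each \(h\) in the span of
  the \(h_i\) has anti-self-dual part \(h_-\) with
  \(\norm h_{L^2}=\sqrt2\norm{h_-}_{L^2}\). So there is a unique \(\eta_0\) in the span
  of the \((h_i)_-\) with \(\int(\zeta+\eta_0)\wedge h_i=0\) for all \(i\), and
  \(\norm{\eta_0}_{L^2}\leqslant\sqrt2\norm\zeta_{L^2}\). Put \(K\xi=K_0\xi+\eta_0\).
  Then \(K\) is equivariant, with a bound on \(H^{10}\) that depends only on the geometry
  bounds, and \(K\xi-\xi\) is closed with zero periods on the \(Z_i\).

  As \(H^{10}\) is an algebra, the contraction principle gives an invariant solution of
  \(\eta=K(\Psi-\Phi_0-Q(\eta))\) of size \(O(\varepsilon)\). For
  \(\Phi=\Phi_0+\eta+Q(\eta)\), the form \(\Phi-\Psi\) is closed with zero periods on the
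  \(Z_i\). So \(\Phi\) is torsion-free. It is smooth, because \(d\) has injective symbol
  on anti-self-dual forms.
\end{proof}

Let \(\Gamma\) be a non-empty admissible graph. Choose \(\delta\) small compared with the
lengths of the edges and the distances between disjoint edges. We call
\(\{\rho<6\delta\}\) the \emph{tube} and \(\{\delta<\rho<6\delta\}\) the \emph{shell}. An
\emph{\(\varepsilon\)-solution} for \(\Gamma\) consists of the following.
\begin{enumerate}
\item A \(T\)-manifold \(N\), made of a piece \(T\times_{T^2}\bC^3\) for each vertex and a
  piece \(T\times_{S^1}(\bC^2\times\bR)\) for each edge, with the stabilisers specified by
  \(\Gamma\). It has an invariant \(\Spin(7)\)-structure \(\Phi_N\) of bounded geometry,
  and a closed invariant four-form \(\Psi_N\). The multi-moment map of \(\Psi_N\) sends
  \(N\) properly to the tube, with preimages of \(\delta\)-balls having bounded diameter,
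  and sends the singular orbits to the corresponding points of \(\Gamma\). Over the shell
  it is a principal bundle, with a connection \(\theta_N\).
\item Tensors \(V\) and \(R\) on \(\bR^4\), with \(\Div V=0\) and
  \(\cD R=-2\pi\sigma_\Gamma\). On \(\{\rho>\delta\}\) they are smooth, \(V\) is uniformly
  positive, and the \(k\)th derivatives of \(V-I\) and \(R-I\wedge I\) are at most
  \(C_k\rho^{-1-k}\).
\end{enumerate}
We require that \(V^{-1}\) on \(\{\rho>\delta\}\) and the matrix \(B\) of \(\Phi_N\) are at
most \(I+o(1)\) at infinity, and that the \(H^{20}\)-norms of
\begin{equation}\label{eq:errors}
  \Psi_N-\Phi_N,\quad\Psi_N-\Phi(V,\theta_N),\quad d\theta_N-F(R),\quad V\wedge V-R
\end{equation}
are at most \(\varepsilon\). The first norm is taken on \(N\), the next two over the shell,
and the last on \(\{\rho>\delta\}\).

\begin{proposition}\label{prop:correct}
  If \(\Gamma\) has an \(\varepsilon\)-solution, then there is a manifold with data
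  \((\Gamma,I)\), provided \(\varepsilon\) is small in terms of \(\Lambda\), \(\delta\), the
  number and directions of the edges, and the bounds above.
\end{proposition}

\begin{proof}
  We first note a Poincar\'e lemma. On a tube \(\{\rho<r\}\), with
  \(\delta\leqslant r\leqslant6\delta\), a closed form of degree at least two has a
  primitive whose Sobolev norms are bounded by its own. The same holds on the shell for a
  closed two-form without flux. To see this, cover the region by pieces of finitely many
  shapes, one at each vertex and a chain along each edge, with no triple overlaps. Take a
  primitive on each piece. On an overlap, two of these differ by a closed form of positive
  degree, which is exact there. So they may be patched using cut-off functions.

  \emph{The manifold.} On the simply-connected set \(\{\rho>\delta\}\), the form \(F(R)\)
  is closed with integral periods. It is therefore the curvature of a connection \(\theta\)
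  on a principal \(T\)-bundle. On the shell, the fluxes of \(d\theta_N-F(R)\) are small and
  integral, so zero. Thus \(F(R)=d(\theta_N+a)\), with \(a\) of size \(O(\varepsilon)\). The
  connections \(\theta\) and \(\theta_N+a\) differ by a flat \(T\)-bundle. This extends over
  the tube, which has the same fundamental group as the shell. Twisting \(N\) by it does not
  alter the local geometry. So we may glue \(N\) to the principal bundle to obtain a manifold
  \(M\), with \(\theta=\theta_N+a\) over the shell. Use a cut-off to define a form \(\Psi\)
  equal to \(\Psi_N\) for \(\rho\leqslant4\delta\) and to \(\Phi(V,\theta)\) for
  \(\rho\geqslant5\delta\). Its contractions with three of the \(U_i\) still give \(d\nu\).

  \emph{Making \(\Psi\) closed.} It follows that, schematically,
  \(d\Psi=\tau_3\wedge\theta^2+\tau_4\wedge\theta\). Here the \(\tau_p\) are systems of
  \(p\)-forms on \(\bR^4\) that vanish for \(\rho\leqslant4\delta\), and \(d\tau_3=0\). By
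  \eqref{eq:torsion}, each is the sum of a term of size \(O(\varepsilon)\) supported in the
  shell, and of terms \(f\,\partial(V\wedge V-R)\) with \(f\) bounded and
  \(\abs{\partial f}\leqslant C/\rho\). Hardy's inequality
  \[
    \int\phi^2\rho^{-2}\,dx\leqslant C\int\abs{\partial\phi}^2\,dx
  \]
  holds, since \(\Gamma\) lies in finitely many lines. So the \(\tau_p\) have size
  \(O(\varepsilon)\) in \(\dot H^{-1}(\bR^4)\), as well as in \(H^{19}\).

  Inverting the Euclidean Laplacian gives \(\tau_3=d\beta\), with \(\beta\) of size
  \(O(\varepsilon)\) in \(H^{19}\). As \(\beta\) is closed for \(\rho<4\delta\), the
  Poincar\'e lemma lets us subtract an exact form so that it vanishes for
  \(\rho\leqslant3\delta\). Then \(d(\Psi-\beta\wedge\theta^2)=\tau_4'\wedge\theta\), where
  \(\tau_4'-\tau_4\) is a product of \(\beta\) and \(d\theta=O(\rho^{-2})\). So \(\tau_4'\) is
  also small in \(\dot H^{-1}\). In the same way \(\tau_4'=d\gamma\), with \(\gamma\) small and
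  zero for \(\rho\leqslant2\delta\). Now
  \(\hat\Psi=\Psi-\beta\wedge\theta^2-\gamma\wedge\theta\) is closed and has multi-moment map
  \(\nu\). Its pointwise projection \(\Phi_0\) to the \(\Spin(7)\)-structures is complete,
  has bounded geometry, and is \(O(\varepsilon)\)-close to it in \(H^{10}\).

  \emph{The solution and its data.} Over each bounded edge \(e\), the fixed set of the circle
  generated by \(n_e\) is a closed four-manifold \(Z_e\). The period on \(Z_e\) of a closed
  invariant form is a fixed multiple of the change of its multi-moment map along \(e\). Apply
  Lemma~\ref{lem:joyce} to \(\hat\Psi\) and the \(Z_e\), obtaining \(\Phi\).

  The function \(\Phi(U_1,\dots,U_4)\) is constant, and vanishes on the singular orbits. As
  \(M/T\) is simply connected, \(\Phi\) has a multi-moment map \(\nu+f\), with
  \(df\in H^{10}\). Now \(M\) has bounded geometry and is quasi-isometric to \(\bR^4\). By the
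  Sobolev inequality, we may normalise \(f\) to lie in \(L^4\), and then \(f\to0\) at
  infinity. Similarly, \(B\leqslant I+o(1)\) at infinity, and \(B\to I\) as \(\rho\to\infty\).
  The maximum principle gives \(B_\infty=I\), and Proposition~\ref{prop:homeo} applies.

  The new graph has the same edge directions as \(\Gamma\). Its unbounded edges lie on the same
  lines, since \(f\to0\), and its bounded edges have the same lengths. So \(f\) takes a single
  value at the vertices of each component, and this value is parallel to every end of the
  component. These ends are not all parallel, so the value is zero. Hence the graph is
  \(\Gamma\).
\end{proof}

\subsection{Moving the graph}

\begin{lemma}\label{lem:open}
  Suppose \(\Gamma\) has distinct ends and that \(M\) has data \((\Gamma,I)\). Then
  \((L\Gamma,I)\) is realised for all \(L\) close to \(1\).
\end{lemma}

\begin{proof}
  Put \(\Gamma'=L\Gamma\) and \(t=\abs{L-1}\). Each vertex \(v\) moves by a vector \(b_v\) of
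  size \(O(t)\), and so does each full line. We construct an \(O(t)\)-solution for \(\Gamma'\),
  with uniform bounds.

  On the part of \(M\) over a tube about \(\Gamma\), define a function \(b\) as follows. Near a
  vertex \(v\), and along any half-line from \(v\), it is \(b_v\). Along a full line, it is the
  translation vector. Along a bounded edge \(e\) from \(v\) to \(v'\), it is \(b_v+f_en_e\),
  where \(f_e\) interpolates so that the final value is \(b_{v'}\). The piece over \(e\) maps
  equivariantly to the three-torus \(T/\exp(\bR n_e)\). Let \(\tau_e\) be the pull-back of an
  invariant volume form. With the right normalisation, the closed form
  \[
    \Psi_N=\Phi+\sum_edf_e\wedge\tau_e
  \]
  has multi-moment map \(\nu+b\), and this sends the singular orbits to \(\Gamma'\). Take
  \(\Phi_N=\Phi\) and \(\theta_N=\theta\).

  For the outer data, put \(W=V_{\Gamma'}-V_\Gamma\) and
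  \[
    V'=V+W,\qquad R'=V\wedge V+2I\wedge W .
  \]
  Then \(\Div V'=0\), \(\cD R'=-2\pi\sigma_{\Gamma'}\) and
  \(V'\wedge V'-R'=2(V-I)\wedge W+W\wedge W\). The contribution of an edge to \(W\) is a multiple
  of \(n_e\otimes n_e\), of size \(t\) times the inverse square of the distance to \(e\). Writing
  \(V-I=V_\Gamma+u\), and recalling that an edge does not interact with itself, we get
  \[
    \abs{V'\wedge V'-R'}\leqslant
    Ct\bigl(\rho^{-2}\abs u+\rho^{-2}(1+\abs x)^{-1}\bigr).
  \]
  This has \(L^2\)-norm \(O(t)\) on \(\{\rho>\delta\}\), by Lemma~\ref{lem:ends}, and the same
  holds for its derivatives.

  On compact parts of the shell, the other errors in \eqref{eq:errors} are clearly \(O(t)\).
  Along an end, \(b\) is constant and the end's own contribution to \(V_\Gamma\) is exactly
  translated. So
  \[
    V'(x+b)-V(x)=u(x+b)-u(x)+O(t\abs x^{-2}).
  \]
  By Lemma~\ref{lem:ends}, this is \(O(t)\) in each Sobolev norm on the shell, which bounds the
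  remaining errors. Finally \(V'=I+V_{\Gamma'}+u\geqslant I-o(1)\) at infinity.
\end{proof}

\subsection{Large graphs}

To start the continuity method we need a model for a vertex. Li
\cite[Theorem~1.1 and Chapter~2]{Li} constructs, for each inner product on the Lie algebra of
the diagonal torus \(T^2\leqslant\SU(3)\), a complete \(T^2\)-invariant Calabi-Yau metric on
\(\bC^3\) with the standard complex volume form. At infinity it is modelled on a flat torus
fibration over \(\bR^4\), with the given inner product on the fibres, except along three rays,
where it is modelled on a fibration by Taub-NUT spaces. In particular, the generators are
bounded and, by \S\ref{sec:bounded}(a), the given inner product is \(B_\infty\).

For a vertex \(v\), let \(Y_v\) be the graph formed by extending its three edges to rays, and
let \(\lt_v\) be the span of their directions. Take Li's metric for the restriction of \(I\) to
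\(\lt_v\), and multiply by the flat plane \(\lt_v^\perp\). This product has an action of \(\lt\),
and dividing by \(2\pi\Lambda\) gives a toric \(\Spin(7)\)-manifold \(M_v\). After translating
\(\nu\), and inverting the action if necessary, \(M_v\) has data \((Y_v,I)\). We write \(q_v\) and
\(u_v\) for its tensors from \S\ref{sec:ends}.

\begin{lemma}\label{lem:glue}
  If \(\Gamma\) has distinct ends, then \((L\Gamma,I)\) is realised for all large \(L\).
\end{lemma}

\begin{proof}
  We construct an \(o(1)\)-solution for \(L\Gamma\) as \(L\to\infty\), with \(\delta=1\) and
  uniform bounds. Here \(\rho\) and \(\cH\) refer to \(L\Gamma\). Fix \(c>0\) so that the balls of
  radius \(10cL\) about the vertices are disjoint and meet only the adjacent edges. Let \(\chi_v\)
  be a cut-off function equal to one within distance \(cL\) of \(v\) and zero beyond \(2cL\).

  \emph{Inner data.} Within distance \(cL\) of \(v\) we use \(M_v\), and along the rest of each
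  edge we use its Taub-NUT model. By the remark after Lemma~\ref{lem:ends}, on a piece of fixed
  length at distance \(cL\) from \(v\) we may identify the two equivariantly, so that their
  four-forms \(\Phi_v,\Phi_e\) and multi-moment maps \(\nu_v,\nu_e\) differ by \(o(1)\) in every
  \(C^k\). This piece retracts to a three-torus, so \(\Phi_v-\Phi_e=d\alpha\), with \(\alpha\)
  invariant and of size \(o(1)\). Up to sign, the contractions of \(\alpha\) with three of the
  \(U_i\) give \(\nu_v-\nu_e\) plus a constant. On the singular orbits both of these vectors are
  parallel to \(n_e\), so the constant can be removed by adding a small multiple of \(\tau_e\) to
  \(\alpha\). For a cut-off \(\chi\) along the edge, \(\Phi_e+d(\chi\alpha)\) is then closed and
  has multi-moment map \(\nu_e+\chi(\nu_v-\nu_e)\). This sends the singular orbits to the edge and
  is a bundle projection over the shell. We obtain \(\Psi_N\) in this way. Let \(\Phi_N\) be its
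  projection to the \(\Spin(7)\)-structures, and let \(\theta_N\) interpolate between the
  connections of the models.

  \emph{Outer data.} Put
  \begin{gather*}
    q'=V_{L\Gamma}\wedge V_{L\Gamma}-\sum_v\chi_v\,V_{Y_v}\wedge V_{Y_v},\qquad
    q=q'+\sum_v\chi_vq_v,\\
    V=I+V_{L\Gamma}+Sq,\qquad R=I\wedge I+2I\wedge(V-I)+q .
  \end{gather*}
  Then \(\Div V=0\) and \(\cD R=-2\pi\sigma_{L\Gamma}\), and \eqref{eq:pointwise} gives the required
  derivative bounds. Define \(z=Sq-\sum\chi_vu_v\). We claim that \(z\) and its derivatives tend to
  zero in \(\cH\) on \(\{\rho>1\}\).

  On the support of \(\chi_v\) we have \(V_{L\Gamma}-V_{Y_v}=O(1/L)\). As the ends are distinct, it
  follows that \(\abs{q'}\leqslant C\rho^{-1}(L+\abs x)^{-1}\). So \(q'\), and hence \(Sq'\), has
  norm \(O(L^{-1/2})\) in \(\cH\). To treat \(S(\chi_vq_v)-\chi_vSq_v\), use Lemma~\ref{lem:ends} to
  split \(q_v\) into a fixed integrable part of compact support and a tail that is as small as we
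  like in the space \(\cH\) of \(Y_v\). The first part contributes
  \((1-\chi_v)\,O(\abs{x-v}^{-4})\), which tends to zero in \(L^2\). The tail contributes a small
  amount, since \(S\) is bounded and the weights for \(L\Gamma\) and \(Y_v\) agree on the support of
  \(\chi_v\). So \(z\to0\) in \(\cH\). The derivatives of \(q\) are uniformly bounded in \(\cH\) on
  \(\{\rho>1/2\}\). By elliptic estimates, those of \(z\) are uniformly bounded in \(\cH\) on
  \(\{\rho>1\}\), and the claim follows by interpolation.

  As \(\abs z\leqslant C\rho^{-2}\), we also have \(z\to0\) uniformly on \(\{\rho>1\}\). Thus \(V\) is
  uniformly positive, being close to the matrix of \(M_v\) near \(v\) and to \(I+V_{L\Gamma}\)
  elsewhere. Similarly \(V\geqslant I-o(1)\) at infinity. Using
  \(q_v=(V_{Y_v}+u_v)\wedge(V_{Y_v}+u_v)\), we find
  \begin{multline*}
    V\wedge V-R=\Bigl(2V_{L\Gamma}+2\sum_v\chi_vu_v+z\Bigr)\wedge z\\
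    +2\sum_v\chi_v(V_{L\Gamma}-V_{Y_v})\wedge u_v+\sum_v(\chi_v^2-\chi_v)\,u_v\wedge u_v .
  \end{multline*}
  The first term is at most \(C\abs z/\rho\). The second is at most
  \(C\sum\chi_v(\rho/L)\abs{u_v}/\rho\). The third is at most \(C\abs{u_v}/\rho\) and is supported at
  distance at least \(cL\) from \(v\). All three tend to zero in \(L^2\), by the claim,
  Lemma~\ref{lem:ends} and dominated convergence. The same applies to their derivatives.

  Finally, on the shell \(V\) differs from the matrix of the model used in \(N\) by a sum of three
  kinds of terms: \(z\); terms of size \(O((L+\abs x)^{-1})\) from distant edges; and the parts of the
  \(u_v\) beyond distance \(cL\) from \(v\). Each tends to zero in every Sobolev norm on the shell.
  Together with the finitely many transition regions, this bounds the other errors in
  \eqref{eq:errors}.
\end{proof}

\subsection{The continuity method}

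Let \(\Gamma\) be non-empty with distinct ends. The set of \(L>0\) for which \((L\Gamma,I)\) is
realised is non-empty by Lemma~\ref{lem:glue}, open by Lemma~\ref{lem:open}, and closed by
Proposition~\ref{prop:compact}. So it contains \(L=1\). The empty graph is realised by
\(T\times\bR^4\).

A general admissible graph is a limit of graphs with distinct ends. Indeed, for each end, with
direction \(n\), choose \(a\in\Lambda\) so that \(n,a\) is part of a basis. Cut the end far out, and
attach rays in the directions \(a\) and \(n-a\). The possible \(a\) are Zariski dense. So we can
arrange that all new directions are distinct, and that the plane containing the end and its two rays
meets each other edge, old or new, in at most one point. Modifying the ends one at a time, all but
finitely many positions of each cut then give an admissible graph. Sending the cuts to infinity and
applying Proposition~\ref{prop:compact} realises \((\Gamma,I)\). With Propositions~\ref{prop:homeo}
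and~\ref{prop:apriori}, we have proved our first main result.

\begin{theorem}\label{thm:bounded}
  Let \(\Gamma\) be an admissible graph and let \(B_\infty\) be an inner product on \(\lt\). Then there
  is a complete toric \(\Spin(7)\)-manifold with data \((\Gamma,B_\infty)\). It has bounded geometry,
  and the volume of large balls of radius \(r\) is comparable to \(r^4\). Conversely, every complete
  toric \(\Spin(7)\)-manifold with bounded generators and finitely many edges has data of this form.
  \qed
\end{theorem}

The fundamental group and the holonomy can be read off from the graph.

\begin{proposition}\label{prop:holonomy}
  Let \(M\) be a complete toric \(\Spin(7)\)-manifold for which \(\bar\nu\) is a homeomorphism. Then
  \(\pi_1(M)=\Lambda/\langle n_e\rangle\). If the \(n_e\) span \(\lt\), then the holonomy is equal to
  \(\Spin(7)\).
\end{proposition}

\begin{proof}
  The singular orbits have codimension at least four, so the first claim follows from the homotopy
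  sequence of the principal bundle over \(\bR^4\setminus\Gamma\). If the \(n_e\) span, we may pass to a
  finite cover and assume that \(M\) is simply connected. By the theorems of de Rham and Berger, the
  holonomy is \(\Spin(7)\), \(G_2\), \(\Sp(2)\), or one of \(\SU(4)\), \(\SU(3)\),
  \(\SU(2)\times\SU(2)\), \(\SU(2)\) and \(1\).

  In the last five cases, the space of parallel sections of \(\Lambda^2_7\) has odd dimension, namely
  \(1,1,3,3,7\). So \(T\) fixes one of them, and preserves a Calabi-Yau structure \((\omega,\Omega)\).
  The action is Hamiltonian, so the principal orbits are Lagrangian. The constant
  \(\Omega(U_1,\dots,U_4)\) is therefore non-zero, which is incompatible with singular orbits.

  For \(\Sp(2)\), a three-dimensional subtorus preserves all three K\"ahler forms and is Hamiltonian for
  each. Its generators and their images under the three complex structures would be twelve independent
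  vectors.

  For \(G_2\), we have \(M=\bR\times M'\), with \(T\) acting trivially on \(\bR\). By \eqref{eq:linear},
  \(\Gamma\) is invariant under a line of translations, so all its edges are parallel. This leaves only
  \(\Spin(7)\).
\end{proof}

\section{Euclidean volume growth}
\label{sec:cones}

We now let the torus at infinity grow. Call a complete metric \emph{asymptotically conical} if its
blow-downs converge, smoothly away from the vertex, to a single cone over a closed smooth manifold.

\begin{theorem}\label{thm:cone}
  Let \(\Gamma\) be an admissible graph whose edge directions span \(\lt\). Then there is a complete toric
  manifold with holonomy equal to \(\Spin(7)\) and Euclidean volume growth, for which \(\bar\nu\) is a
  homeomorphism and the graph is \(\Gamma\). If \(\Gamma\) has distinct ends, this manifold is
  asymptotically conical, and the graph of the cone consists of the rays from the origin in the directions
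  of the ends.
\end{theorem}

\begin{proof}
  Fix a basis of \(\lt\), and let \((M_j,g_j)\) have data \((\Gamma,jI)\). Then \(j^{-1}g_j\) has data
  \((j^{-2}\Gamma,I)\). The constants of Proposition~\ref{prop:apriori} do not depend on the positions of
  the edges, so
  \begin{equation}\label{eq:noncollapse}
    \vol D_r\geqslant vr^8\qquad\text{in }M_j,\text{ for }r\leqslant\sqrt j .
  \end{equation}
  Let \(E\) be a closed ball about the origin that meets every edge. Choose \(p_j\) over the origin, and let
  \(r_j\) be the greatest distance from a point of \(\nu^{-1}(E)\) to the orbit of \(p_j\). As
  \(\nu^{-1}(E)\) is connected, it has points at every smaller distance.

  The fixed basis is adapted for \(j^{-1}g_j\). In a limit of these metrics, the limit points of
  \(\nu^{-1}(E)\) lie in one fibre of \(\nu\). So Lemma~\ref{lem:fibre} gives \(r_j/\sqrt j\to0\).

  \emph{Bounding the generators.} Let \(s_j\geqslant r_j\) with \(s_j/\sqrt j\to0\). We claim that the fixed
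  basis is adapted for \(s_j^{-2}g_j\), along a subsequence. Choose any adapted bases, and pass to a limit
  \((X,p)\). It has Euclidean volume growth by \eqref{eq:noncollapse}. The circle generated by each \(n_e\)
  has a fixed point within distance one of \(p_j\), and \(T\) is a product of four such circles. So the
  orbit of \(p_j\) has diameter at most \(8\). A tangent cone at infinity of \(X\) is therefore graded, with
  \(k=0\). By Lemma~\ref{lem:fibre}, its multi-moment map vanishes only at the vertex.

  That map is a limit of linear images of \(\nu\). So there are a radius \(R\) and an ellipsoid \(E'\) about
  the origin such that, in \(X\), \(\nu\) sends \(D_2(p)\) into \(\frac14E'\) and sends \(\partial D_R(p)\)
  outside \(2E'\). For large \(j\), we conclude that \(\nu^{-1}(E')\subset D_R(p_j)\), and that every edge
  meets \(\frac12E'\). By (B), the lattice \(\Lambda\) has no short vectors in the adapted coordinates, so
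  \(\vol T\) is bounded below. Now \eqref{eq:L1} and \eqref{eq:main} bound the mass of \(\sigma_\Gamma\) in
  \(\frac34E'\). The trace of this measure is \(\sum\abs{n_e}\) times arc length, and each unbounded edge has
  a definite length in \(\frac34E'\). So the vectors \(n_e\) of the unbounded edges are bounded in the adapted
  coordinates. They span \(\lt\), and four independent lattice vectors have determinant bounded below. Four of
  them thus form an adapted basis, which proves the claim.

  \emph{The limit.} Take \(s_j=r_j\). The rescaled multi-moment map \(r_j^{-4}\nu\) is bounded on
  \(\nu^{-1}(E)\), so \(r_j\) is bounded below. If \(r_j\to\infty\), the limit has points of one fibre at every
  distance in \((0,1)\) from the orbit of \(p\), contrary to Lemma~\ref{lem:fibre}. So we may assume that
  \(r_j\) has a positive limit. Then the unscaled \(M_j\) subconverge to a space \(X\), with \(B\) bounded on
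  bounded sets. The maps \(\nu\) are locally equicontinuous and the graph is fixed, so \(X\) is smooth by
  Proposition~\ref{prop:regular}. It is complete and toric, with effective action by (B), and it has Euclidean
  volume growth.

  Each tangent cone at infinity \(C\) of \(X\) is a limit of \(s_j^{-2}g_j\), for some slowly growing
  \(s_j\to\infty\). By the claim, \(T\) acts on \(C\) fixing the vertex, and \(s_j^{-4}\nu\) converges to a map
  that vanishes only at the vertex. Hence \(\abs\nu\geqslant cR^4\) on \(\partial D_R(p)\subset X\), for large
  \(R\). So \(\nu\) is proper on \(X\), and \(\bar\nu\) is a homeomorphism. Preimages of compact sets are
  uniformly bounded in the \(M_j\), so \eqref{eq:main} shows that the graph of \(X\) is \(\Gamma\).
  Proposition~\ref{prop:holonomy} gives the holonomy.

  Suppose the ends are distinct. A small ball about any non-zero point of \(\bR^4\) then meets at most one edge
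  of \(s_j^{-4}\Gamma\), for large \(j\). By Proposition~\ref{prop:regular}, \(C\) is smooth away from its vertex,
  and its graph follows from \eqref{eq:main}. Colding \& Minicozzi \cite{CM} show that a Ricci-flat manifold of
  Euclidean volume growth has a unique tangent cone at infinity as soon as one such cone has a smooth link. This
  completes the proof.
\end{proof}

\section{Specialisation to \texorpdfstring{\(G_2\)}{G2} and examples}
\label{sec:G2}

A torsion-free \(G_2\)-manifold \((M^7,\varphi)\) with an action of \(T^3\) is toric when \(S^1\times M^7\), with
\(\Phi=e^0\wedge\varphi+{*\varphi}\), is a toric \(\Spin(7)\)-manifold. Its multi-moment map takes values in
\(\lt^3\times\bR\), with three components coming from \(\varphi\) and one from \(*\varphi\). The edges of its graph
are parallel to \(\lt^3\), see \cite{MS-G2}.

\begin{theorem}\label{thm:G2}
  Let \(\Gamma\subset\lt^3\times\bR\) be an admissible graph with all edges parallel to \(\lt^3\).
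  \begin{enumerate}
  \item For each inner product \(B_\infty\) on \(\lt^3\), there is a complete toric \(G_2\)-manifold with bounded
    generators and data \((\Gamma,B_\infty)\).
  \item If the edge directions span \(\lt^3\), there is also a complete toric \(G_2\)-manifold with graph \(\Gamma\)
    and Euclidean volume growth. It is asymptotically conical when \(\Gamma\) has distinct ends.
  \end{enumerate}
  When the edge directions span \(\lt^3\), all these manifolds have holonomy equal to \(G_2\).
\end{theorem}

\begin{proof}
  Apply Theorem~\ref{thm:bounded} to \(T^3\times S^1\), with the generator \(U_4\) of the last factor of unit length
  and orthogonal to \(\lt^3\). By Lemma~\ref{lem:ends}(i), \(U_4\) is parallel, so \(B(U_4,\any)\) is constant. As
  the orbits generate \(\pi_1(M)\), the closed form \(U_4^\flat\) defines an equivariant map to \(S^1\). This
  exhibits \(M\) as a Riemannian product \(S^1\times M^7\), proving (i).

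  For (ii), let \(M_j^7\) have data \((\Gamma,jI)\). Proposition~\ref{prop:apriori}, applied to the product with a
  circle of length \(2\pi\sqrt j\), gives the analogue of \eqref{eq:noncollapse}. Now follow the proof of
  Theorem~\ref{thm:cone}, measuring \(r_j\) in \(M_j^7\) and applying \S\ref{sec:limits} to these products, with
  \(U_4\) always rescaled to unit length. There are three changes. It is the \(T^3\)-orbits that have bounded
  diameter, so the tangent cones at infinity are \(\bR\times C^7\), graded with \(k=1\). In \eqref{eq:L1} the length
  of the circle cancels, and the unbounded edges supply an adapted basis of \(\lt^3\). Finally, rescaling by \(s\)
  divides the first three components of \(\nu\) by \(s^3\) and the last by \(s^4\); this does not alter the edge
  directions. The rest of the argument is the same.

  If the edges span \(\lt^3\), the fundamental group is finite. Were the holonomy smaller than \(G_2\), the universal
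  cover would split off \(\bR^m\), with \(m\) equal to \(1\), \(3\) or \(7\). The torus would then fix a linear
  coordinate on this factor, and \eqref{eq:linear} would make all edges parallel.
\end{proof}

Suppose the edge directions span, and let \(h\) be the first Betti number of the one-point compactification of
\(\Gamma\). By Alexander duality, \(h=b_2(\bR^4\setminus\Gamma)\). The spectral sequence of the principal bundle then
gives \(b_2(M)=h-4\) for \(\Spin(7)\), and \(b_2(M)=h-3\) for \(G_2\).

\begin{example}
  Take \(k\geqslant4\) disjoint lines, no two parallel, whose primitive vectors generate \(\Lambda\). For each inner
  product on \(\lt\) we get a complete simply-connected manifold with holonomy \(\Spin(7)\), quartic volume growth and
  \(b_2=k-4\). Theorem~\ref{thm:cone} gives an asymptotically conical one with the same Betti number. In particular,
  asymptotically conical toric \(\Spin(7)\)-manifolds occur in infinitely many diffeomorphism types. Similarly,
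  \(k\geqslant3\) lines with directions generating the lattice of \(T^3\) give holonomy \(G_2\) and \(b_2=k-3\).
\end{example}

\begin{example}
  Let \(U_1,\dots,U_4\) be an integral basis. There is an admissible tree with three vertices, whose ends have
  directions \(U_1,\dots,U_4\) and \(-\sum U_i\), and whose bounded edges are parallel to \(U_1+U_2\) and
  \(U_1+U_2+U_3\). For any lengths of these two edges, it gives a simply-connected asymptotically conical
  \(\Spin(7)\)-manifold with \(b_2=0\). The corresponding tree for \(T^3\) has two vertices, and is the graph of the
  Bryant-Salamon metric on \(S^3\times\bR^4\), see \cite{MS-G2}. By Theorem~\ref{thm:G2}, it is also the graph of a
  complete metric with holonomy \(G_2\) for each member of the six-parameter family of flat metrics on \(T^3\).
\end{example}

\begin{remark}
  The links of the asymptotic cones are nearly K\"ahler six-manifolds with \(T^3\)-symmetry and nearly parallel
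  \(G_2\)-manifolds with \(T^4\)-symmetry, of the types considered in \cite{MN,Dixon} and \cite{RS}. They have one
  singular orbit for each end of \(\Gamma\).
\end{remark}

\end{document}
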